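\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[colorlinks=true]{hyperref}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\CO}{\mathcal O}\newcommand{\CC}{\mathcal C}\newcommand{\CL}{\mathcal L}
\newcommand{\CS}{\mathcal S}\newcommand{\CK}{\mathcal K}\newcommand{\CW}{\mathcal W}
\newcommand{\CX}{\mathcal X}\newcommand{\CU}{\mathcal U}\newcommand{\CH}{\mathcal H}
\newcommand{\CF}{\mathcal F}\newcommand{\CG}{\mathcal G}\newcommand{\CN}{\mathcal N}
\newcommand{\fp}{\mathfrak p}\newcommand{\ff}{\mathfrak f}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\sD}{\mathscr D_q^\epsilon}\newcommand{\bv}{\mathbf v}\newcommand{\be}{\mathbf e}
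\newcommand{\N}{\mathrm N}\newcommand{\RH}{\mathrm H}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Herm}{Herm}\DeclareMathOperator{\ram}{ram}
\DeclareMathOperator{\tp}{top}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sol}{Sol}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Selmer groups in twists of CM abelian varieties]{Selmer groups in twists of CM abelian varieties, ordered by conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the distribution of the $\fp$-Selmer ranks in the $p$-th twists of a CM abelian variety, ordered by conductor, when the $\fp$-torsion is simple and $\fp$ is stable under complex conjugation. When $\fp$ divides $1-\omega$ exactly once, for $\omega$ a primitive $p$-th root of unity, we determine the distribution of the whole $\fp^\infty$-Selmer group. The error terms save a power of the logarithm. For $p\geq5$ we also show that at most $X^{3/p+o(1)}$ twisted Fermat equations of conductor up to $X$ are solvable over a number field containing $\omega$.
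\end{abstract}
\maketitle

\section{Introduction}
\subsection{Twisted Fermat curves}
Fix an odd prime $p$ and a number field $F$, and consider the equations $x^p+y^p=\delta$ with $\delta\in F^\times/F^{\times p}$. Over suitable totally real fields, Diaconu and Tian \cite{DT} found infinitely many without solutions. When $\mu_p\subset F$, Shu \cite[Theorem 1.1]{Shu} showed that a proportion at least $\prod_{i\geq1}(1+p^{-i})^{-1}$ has no solutions. That proportion is measured along the ``fan-structure'' of Klagsbrun, Mazur and Rubin \cite{KMR}, in which the number of ramified primes is fixed first and the primes grow at very different rates.

Assume $\mu_p\subset F$, and order $\delta$ by the norm of the conductor of $F(\sqrt[p]{\delta})/F$. There are $\asymp X(\log X)^{p-2}$ classes for which this norm is at most $X$. Let $\Sol_p(X)$ count those for which the equation has a solution in $F$.

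\begin{thm}\label{Fermat}
There are constants $c,C>0$, depending on $F$ and $p$, with the following properties.
\begin{itemize}
\item[(1)] $\Sol_3(X)\ll X(\log X)^{1-c}$.
\item[(2)] If $p\geq5$, then $X^{2/p-\varepsilon}\ll_\varepsilon\Sol_p(X)\ll X^{3/p}(\log X)^C$ for every $\varepsilon>0$.
\end{itemize}
\end{thm}

Granville \cite[\S11]{Gr} obtained power savings for twists of superelliptic curves over $\Q$ under the $abc$ conjecture. Part (2) is unconditional, and follows from a descent and the uniform Mordell theorem. We expect the true exponent to be $2/p$, but have not proved this. Part (1) is a consequence of the results on Selmer groups below.

\subsection{Selmer groups in twists of CM abelian varieties}
Now let $p$ be any prime, $\omega$ a primitive $p$-th root of unity, and $F$ any number field. Let $K$ be a CM field and $\CO\ni\omega$ an order of $K$ stable under the complex conjugation $x\mapsto\bar x$. Let $A/F$ be an abelian variety of dimension $[K:\Q]/2$ with an embedding $\CO\hookrightarrow\End_F(A)$. If the given CM order does not contain $\omega$, one first passes to the Serre tensor, as in \cite{Shu}. We assume throughout:
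\begin{itemize}
\item[(\textbf{H1})] $\fp$ is an invertible prime of $\CO$ above $p$, and $\bar\fp=\fp$.
\item[(\textbf{H2})] $T=A[\fp]$ is a simple $\F_p[G_F]$-module.
\end{itemize}
Write $R=\CO_\fp$, $k=\CO/\fp=\F_q$, $d=\mathrm{ord}_\fp(1-\omega)$ and $F_i=F(A[\fp^i])$. Put $\epsilon=1$ if $\fp$ is ramified over the maximal real subfield of $K$, and $\epsilon=1/2$ if it is inert.

\begin{defn}[\cite{Shu}]
The symplectic $(\epsilon=1)$ and unitary $(\epsilon=1/2)$ distributions are
\[\sD(r)=\prod_{i\geq0}(1+q^{-i-\epsilon})^{-1}\prod_{i=1}^r\frac{q^{1-\epsilon}}{q^i-1},\qquad r\geq0.\]
\end{defn}

Let $\CC(X)$ be the set of characters $\chi:G_F\to\langle\omega\rangle$ whose conductor satisfies $\N\ff_\chi\leq X$, and let $\PP_X$ be the uniform probability on it. Let $A_\chi=\CO_\chi\otimes_\CO A$ be the twist of $A$ by $\chi$, so that $A_\chi[\fp]=T$. Let $\Sel^0(\chi)\subset\Sel_\fp(A_\chi)$ be spanned by the Kummer image of the torsion points and by the Selmer classes inflated from $F_d/F$. If $F\neq F_1$, or if $F_d/F$ is cyclic, it is just the image of the torsion points.

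\begin{thm}\label{first}
There is $c>0$ such that, uniformly in $r\geq0$,
\[\PP_X\bigl(\dim_k\Sel_\fp(A_\chi)/\Sel^0(\chi)=r\bigr)=\sD(r)+O((\log X)^{-c}).\]
\end{thm}

Shu \cite[Theorem 1.4]{Shu} obtains this law along the fan-structure. That theorem also requires $k=\F_p$ or $\F_{p^2}$, a symmetric isogeny of degree prime to $p$, and a condition on the fields $F_i$ which makes $F_d/F$ cyclic.

For a finite $R$-module $\Gamma$, let $\Herm^\times(\Gamma)$ be the set of perfect hermitian pairings $\Gamma\times\Gamma\to K_\fp/R$. Our main result describes the whole Selmer module.

\begin{thm}\label{main}
Assume $d=1$.
\begin{itemize}
\item[(1)] For every finite $R$-module $\Gamma$ there is $c>0$ such that
\[\PP_X\bigl(\Sel_{\fp^\infty}(A_\chi)\cong\Gamma\bigr)=\sD(0)\,\frac{|\Herm^\times(\Gamma)|}{|\Aut_R(\Gamma)|}+O((\log X)^{-c}).\]
\item[(2)] There is $c>0$ such that $\PP_X\bigl(\Sel_{\fp^\infty}(A_\chi)\text{ is infinite}\bigr)\ll(\log X)^{-c}$.
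\end{itemize}
\end{thm}

By (2), the law in (1) is also that of $\Sha(A_\chi)[\fp^\infty]$. For a fixed CM abelian variety, the hypotheses exclude only finitely many of the primes stable under conjugation (\S\ref{almostall}). One might hope to remove them altogether, but this is impossible.

\begin{prop}\label{sharp}
Theorem \ref{main}(1) is false in general without the hypothesis $d=1$. Theorem \ref{first} is false in general without $(\mathbf{H2})$.
\end{prop}

\subsection{Rank growth in cyclic extensions}
\begin{coro}\label{growth}
Assume $d=1$. For some $c>0$, the average of $\rank A_\chi(F)$ over $\CC(X)$ is $O((\log X)^{-c})$. Among the cyclic extensions $L/F$ of degree $p$ with conductor of norm at most $X$, the proportion with $\rank A(L)>\rank A(F)$ is $O((\log X)^{-c})$.
\end{coro}
\begin{proof}
If $\Sel_{\fp^\infty}(A_\chi)$ is finite, so is $A_\chi(F)$. Also $\rank A(L)=\sum_\chi\rank A_\chi(F)$, summed over the characters of $\Gal(L/F)$. So Theorem \ref{main}(2) gives the second assertion. By \cite[Theorem 1.1]{Sm2}, $\exp(m\rank A(L))$ has bounded average for fixed small $m>0$. The first assertion follows by Cauchy--Schwarz.
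\end{proof}

In \cite[Theorem 1.6]{Shu} the rank is shown to be unchanged for a positive proportion of $L$. On the other hand, \cite[Theorem 1.8]{Shu} asserts that a positive proportion of twists have odd $\CO$-rank when $\epsilon=1$, assuming finiteness of $\Sha$ and conditions on discriminants. Its proof uses that a finite $\Sha(A_\chi)[\fp^\infty]$ has $\fp$-torsion of even dimension. For odd $p$ this step fails: by Theorem \ref{main}, the module $R/\fp^2$ occurs with density $\sD(0)/q$.

\subsection{Some general remarks}
The closest earlier work is that of Smith \cite{Sm1,Sm2}, who finds the distribution of $\ell^\infty$-Selmer groups in many twist families, with error $\exp(-c(\log\log\log X)^{1/2})$. His main theorem \cite[Theorem 2.14]{Sm2} treats modules that are not self-dual, and quadratic twists of modules without extra endomorphisms. Our modules belong to neither class. Bartel and Morgan \cite{BM} prove laws like Theorem \ref{first} for quadratic twists over $\Q$ with extra endomorphisms and rational $2$-torsion. Castillo, de Faveri and Dunn \cite{CFD} obtain rank zero for a positive proportion of quartic twists over $\Q(i)$ by analytic methods. Measures like the one in Theorem \ref{main} govern the cokernels of random $p$-adic hermitian matrices; see Lee \cite{Lee}.

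We take the Markov chain of \S\ref{sec:first} from \cite{KMR,Shu}. From Smith we take the plan of dividing the family into grids, differencing the Cassels--Tate pairing over boxes, and finishing with a bilinear estimate. Koymans and Smith \cite{KS} obtained strong savings for the first of these pairings by a trilinear large sieve.

The new step is in \S\ref{sec:higher}. We write cocycles on a free group covering the Galois group, as in Fox calculus (cf.\ \cite{Mo}). The lower Selmer groups are then cut out by functions of few primes, so repeated Cauchy--Schwarz removes them. Lifting Frobenius elements at random extends the next pairing to the whole grid. A reciprocity law controls its diagonal entries. The argument reaches depth $c\log\log X$, which gives the error terms.

We do not treat split primes, twists of order $p^n$ with $n\geq2$, or the higher Selmer groups when $d\geq2$.

\section{Examples and applications}
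\subsection{Elliptic curves}
Let $F\ni\sqrt{-3}$, let $b\in F$ be a non-cube, and take $A:y^2=x^3+b$ with $p=2$. Then $k=\F_4$, $d=1$ and (\textbf{H2}) holds. So Theorem \ref{main} applies to the quadratic twists of this curve, which is one of the exceptions listed in \cite[\S3.1]{Sm2}. For the quadratic twists of $y^2=x^3-x$ over $\Q(i)$ we have $d=2$, and Theorem \ref{first} applies.

\subsection{Fermat curves}
Let $p\geq3$ and $\mu_p\subset F$. The Jacobians of the curves $y^p=x(\delta-x)$ form a twist family with $\CO=\Z[\omega]$, $k=\F_p$, $d=1$ and $\epsilon=1$. So Theorem \ref{main} applies. For $p=3$, the $3$-primary part of $\Sha$ is $0$, $R/\fp^2$ or $k^2$ with densities $\alpha$, $\alpha/3$ and $\alpha/24$, where $\alpha=0.6390\ldots$.

\subsection{General CM abelian varieties}\label{almostall}
Let $\End_F(A_0)$ be the ring of integers of a CM field $\mathbb K$ of degree $2\dim A_0$. By Faltings' theorem, the Frobenius endomorphisms generate an order of $\mathbb K$. Suppose $p$ is prime to the discriminant of this order, and put $\CO=\CO_{\mathbb K}[\omega]$ and $A=\CO\otimes_{\CO_{\mathbb K}}A_0$. Then every $\fp\mid p$ is invertible, has $d=1$ and satisfies (\textbf{H2}). Hence Theorem \ref{main} holds above all but finitely many conjugation-stable primes of $\mathbb K$.

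\section{Twists and their pairings}
\subsection{Local conditions}
Put $\lambda=\omega-1$ and $W=K_\fp/R$. The Tate module $T_\fp A$ is free of rank one over $R$. So $G_F$ acts on it by a character $\psi$, and $\psi\bar\psi$ is the cyclotomic character. Thus $W_\chi=A_\chi[\fp^\infty]$ is $W$ with the action $\psi\chi$. We identify $k$ with $T=W_\chi[\fp]$, by $x\mapsto x/\lambda$ when $d=1$.

Hypothesis (\textbf{H2}) says that the values of $\psi$ generate the ring $k$. So $F=F_1$ forces $k=\F_p$ and $\epsilon=1$. If $p=2$ and $\epsilon=1$, then $\psi^2\equiv1\pmod\fp$, so $F=F_1$; moreover $d\geq2$. In all cases $\mu_p\subset F_1$.

The inverse different of $R/\Z_p$ has a generator $\partial$ with $\bar\partial=-\partial$. Then $\Tr(\partial x\bar y)$ is a perfect alternating pairing on $T_\fp A_\chi$ with values in $\Z_p(1)$. Likewise $x\bar y$ induces perfect sesquilinear pairings $h_v$ on $\RH^1(F_v,T)$ with values in $k$. By local duality \cite[Proposition 3.8, Example 3.11]{BK}, the Kummer image $\CL_v(\chi)\subset\RH^1(F_v,T)$ is its own orthogonal complement.

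Fix a finite set $S$ of places containing the infinite places, the places above $p$ and those of bad reduction. Choose it so that the rings of $S$-integers of $F$ and of $F_1$ are principal. For finite $\Sigma\supset S$, let $G_{F,\Sigma}$ be the Galois group of the maximal extension unramified outside $\Sigma$. Since $p\nmid[F_1:F]$, a class in $\RH^1(G_{F,\Sigma},T)$ that is trivial at $S$ is zero. By Poitou--Tate duality, a class in $\RH^2(G_{F,\Sigma},T)$ that is trivial at $\Sigma$ is also zero.

A \emph{marked prime} is a prime $v\notin S$ with a nontrivial character $\CO_v^\times\to\langle\omega\rangle$, which we also view as a character of inertia. A prime at which $\chi$ ramifies is marked by $\chi$. For each marked prime fix a decomposition group $G_v$, a Frobenius element $\sigma_v\in G_v$, and an inertia element $\tau_v\in G_v$ on which the marking equals $\omega$. There is $t_v\in\F_p^\times$ such that
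\begin{equation}\label{cup}
\mathrm{inv}_v(\phi\cup\phi')=t_v\bigl(\phi(\sigma_v)\phi'(\tau_v)-\phi(\tau_v)\phi'(\sigma_v)\bigr)
\end{equation}
for homomorphisms $\phi,\phi':G_v\to\F_p$, one of which is unramified.

Call $v$ \emph{critical} if it splits completely in $F_d$. If $\chi$ ramifies at a critical $v$, and $\phi$ is a cocycle with values in $W_\chi$, put
\[o_v(\phi)=\phi(\sigma_v)-\frac{\psi\chi(\sigma_v)-1}{\lambda}\,\phi(\tau_v).\]

\begin{lem}\label{local}
Let $v\notin S$. If $\chi$ is unramified at $v$, or $v$ is not critical, then $\CL_v(\chi)$ is the unramified subgroup. Otherwise $\CL_v(\chi)=\ker o_v$, and
\[h_v(\phi,\phi')=t_v\bigl(o_v(\phi)\overline{\phi'(\tau_v)}-\phi(\tau_v)\overline{o_v(\phi')}\bigr).\]
\end{lem}
\begin{proof}
Here $\CL_v(\chi)$ is the kernel of $\RH^1(F_v,T)\to\RH^1(F_v,W_\chi)$. Let $a\neq0$ generate the ideal spanned by $\psi\chi(G_v)-1$. If $a$ is a unit, then $\RH^1(F_v,T)=0$. Otherwise the kernel is spanned by $(\psi\chi-1)/a$ modulo $\fp$. This is ramified exactly when $\chi$ is ramified and $(a)=(\lambda)$. The last formula follows from \eqref{cup}, since $\CL_v(\chi)$ is isotropic.
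\end{proof}

The same computation applies globally. The Kummer image of the torsion is the kernel of $\Sel_\fp(A_\chi)\to\Sel_{\fp^\infty}(A_\chi)$. It is zero if $F\neq F_1$, and then $\RH^1(F_d/F,T)=0$ too. If $F=F_1\neq F_d$, it is a line in $\RH^1(F_d/F,T)$. If $F=F_d$ and $\chi$ ramifies outside $S$, it is spanned by $(\psi\chi-1)/\lambda$.

\subsection{Cassels--Tate pairings}
In this subsection $d=1$. Write
\[\CS=\Sel_{\fp^\infty}(A_\chi),\qquad V_n=\lambda^{n-1}\bigl(\CS[\lambda^n]\bigr).\]
Then $V_1=\Sel_\fp(A_\chi)/\Sel^0(\chi)$, and the dimensions of the $V_n$ determine the module $\CS$.

The pairing $\Tr(\partial x\bar y)$ gives a Cassels--Tate pairing $\langle\ ,\ \rangle$ on $\CS$. It is antisymmetric, its kernel is the maximal divisible subgroup, and $\langle ax,y\rangle=\langle x,\bar ay\rangle$ for $a\in R$ \cite[Theorems 1 and 2]{Fl}. Writing $\langle ax,y\rangle=\Tr(\partial a[x,y])$ defines a hermitian pairing $[\ ,\ ]$ with values in $W$. Put
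\[B_n(\lambda^{n-1}x,y)=[x,y]\in T=k\qquad(x\in\CS[\lambda^n],\ y\in V_n).\]
The form $B_n$ on $V_n$ has radical $V_{n+1}$. Since $\bar\lambda/\lambda\equiv-1\pmod\fp$, it is $(-1)^n$-hermitian, that is, $B_n(y,x)=(-1)^n\overline{B_n(x,y)}$.

\begin{lem}\label{CT}
Let $\Sigma'$ consist of $S$ and the primes where $\chi$ ramifies.
\begin{itemize}
\item[(1)] A cocycle $G_{F,\Sigma'}\to W_\chi$ is Selmer if and only if it satisfies the local conditions at $S$ and equals $\lambda\phi$ for a cocycle $\phi:G_{F,\Sigma'}\to W_\chi$.
\item[(2)] After scaling $\partial$ by a fixed element of $\Z_p^\times$, we have for such $\phi$ and for $y\in\Sel_\fp(A_\chi)$
\[[\lambda\phi,y]=\sum_{v\in\Sigma'}h_v(\beta_v,y).\]
Here $\beta_v\in\RH^1(F_v,T)$ is any class whose image differs from $\phi|_{G_v}$ by a Kummer class. For $v\notin S$ the term is $t_vo_v(\phi)\overline{y(\tau_v)}$ if $v$ is critical, and is zero otherwise.
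\end{itemize}
\end{lem}
\begin{proof}
The Kummer images in $\RH^1(F_v,W_\chi)$ are divisible. So the obstruction in $\RH^2(G_{F,\Sigma'},T)$ to dividing a Selmer class by $\lambda$ is locally trivial, hence zero. Coboundaries are divisible by $\lambda$, so the cocycle itself can be divided.

Conversely, let $v\in\Sigma'\setminus S$ and choose $z\in W$ with $\lambda z=\phi(\tau_v)$. Subtracting the coboundary of $z$ from $\phi|_{G_v}$ gives a cocycle that vanishes on inertia. It therefore takes values in $W[\lambda]$. So $\lambda\phi$ is trivial at $v$, and this cocycle can serve as $\beta_v$. If $v$ is critical, its value at $\sigma_v$ is $o_v(\phi)$. If not, $\RH^1(F_v,T)=0$. Outside $\Sigma'$, unramified classes in $\RH^1(F_v,W_\chi)$ vanish.

The displayed sum is the usual expression for the Cassels--Tate pairing when one argument is globally divisible \cite[proof of Proposition I.6.9]{Mi}. Indeed, the induced pairing $W[\lambda]\times W[\bar\lambda]\to\mu_p$ is $\pm\Tr(\partial\lambda^{-1}x\bar y)$.
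\end{proof}

\section{Grids of characters}
From now on $X$ is large and $\ell=\log\log X$. A quantity is \emph{negligible} if it is $O((\log X)^{-c})$ for some $c>0$. Constants may depend on $F,A,\fp$ and on the fixed parameters $\theta,g$ below. We write $\nu(\fa)$ for the number of prime factors of $\fa$.

\subsection{Decomposition into grids}
A prime $v\notin S$ is \emph{small} if $\N v\leq\exp(\ell^4)$, and \emph{large} otherwise. Put $\Delta=\exp(-\ell^2)$, and cut $(\exp(\ell^4),\infty)$ into consecutive intervals $(Y/(1+\Delta),Y]$.

Given $\chi$, let $\Sigma$ consist of $S$ and the small primes where $\chi$ ramifies. The \emph{type} of a large marked prime $v$ records:
\begin{itemize}
\item a label in $\{1,\dots,p-1\}$ that distinguishes the markings of one prime;
\item the constant $t_v$, and the restriction of the marking to the $\Sigma$-units of $F$;
\item whether $v$ splits completely in $F_1$, and whether it is critical;
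\item if $v$ splits completely in $F_1$, the functional $\phi\mapsto\phi(\sigma_v)$ on $\RH^1(G_{F,\Sigma},T)$.
\end{itemize}
There are $\exp(O(|\Sigma|))$ types.

Suppose that the large ramified primes of $\chi$ lie in distinct intervals, with right endpoints $X_1<\dots<X_r$. Let $P_i$ be the set of marked primes with the same interval and type as the $i$-th of them. The \emph{grid} of $\chi$ is $\CX=P_1\times\dots\times P_r$.

The ring of $\Sigma$-integers is principal. So by class field theory each $\bv=(v_i)\in\CX$ gives a unique character $\chi_\bv$ that agrees with $\chi$ locally at $\Sigma$ and has marked primes $v_1,\dots,v_r$ outside $\Sigma$. Two grids, as sets of characters, are equal or disjoint. After fixing a base point $\bv^0$, we have
\begin{equation}\label{product}
\chi_\bv=\chi_{\bv^0}\prod_{i=1}^r\omega^{u_{v_i}}.
\end{equation}
Here $u_{v_i^0}=0$. For any other $v\in P_i$, the homomorphism $u_v:G_F\to\F_p$ is locally trivial at $\Sigma$, is ramified only at $v$ and $v_i^0$, and takes the values $1$ and $-1$ at $\tau_v$ and $\tau_{v_i^0}$.

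Write $t_i$ for the value of $t_v$ on $P_i$, and $\CK$ for the set of critical indices. Put
\[\CW_1=\{i\in\CK:(\log X)^{1/4}\leq\log X_i\leq(\log X)^{1/2}\},\qquad
\CW_2=\{i\in\CK:\log X_i\geq(\log X)^{3/4}\}.\]

\begin{prop}\label{grids}
There are $c_0,C_0>0$ such that the following holds for each fixed $\theta\in(0,1)$. All but a negligible proportion of $\CC(X)$ lies in grids that are contained in $\CC(X)$ and satisfy:
\begin{itemize}
\item[(G1)] $r\leq C_0\ell$ and $|\Sigma|\leq\theta\ell$.
\item[(G2)] $|P_i|\geq X_i\exp(-\ell^3)$ for all $i$.
\item[(G3)] $|\CW_1|,|\CW_2|\geq c_0\ell$. If $F=F_1\neq F_d$, some index is not critical.
\item[(G4)] A class in $\RH^1(G_{F,\Sigma},T)$ that vanishes at $\sigma_{v_i}$ for all $i\in\CK$ is inflated from $F_d/F$.
\end{itemize}
\end{prop}
We call such grids \emph{good}.

\begin{proof}
By Wright \cite{Wr}, $|\CC(X)|\asymp X(\log X)^{b-1}$ with $b=(p-1)/[F(\mu_p):F]$. The marked primes determine a character up to $O(1)$ choices. We use the bound
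\[\sum_{n\leq x}f(n)\ll\frac{x}{\log x}\sum_{n\leq x}\frac{f(n)}n\]
for nonnegative multiplicative $f$ that are bounded on prime powers \cite[Theorem III.3.5]{Te}. Let $0\leq z_v\leq2$, and let $\fa$ be squarefree and prime to $S$ with $\N\fa\leq\sqrt X$. Averaging over $\CC(X)$, we get
\begin{equation}\label{HT}
\E\Bigl[1_{\fa\mid\ff_\chi}\prod_{v\mid\ff_\chi\fa^{-1},\ v\notin S}z_v\Bigr]\ll\frac{p^{\nu(\fa)}}{\N\fa}\exp\Bigl((p-1)\sum_{\N v\leq X,\ \N v\equiv1\,(p)}\frac{z_v-1}{\N v}\Bigr).
\end{equation}
Take $\fa=1$, and $z_v=2$ or $1/2$ on the relevant set of primes, with $z_v=1$ elsewhere. Markov's inequality and Chebotarev's theorem show that (G1) and (G3) fail with negligible probability.

For (G4), let $\fa$ be the product of the small ramified primes. There are $O(q^{\nu(\fa)})$ classes $\phi$ to consider. If $\phi$ is not inflated from $F_d/F$, it cuts out a proper extension $L$ of $F_d$. This field is Galois over $F$, has bounded degree, and satisfies $\log d_L\ll\ell^5$. A large critical prime with $\phi(\sigma_v)=0$ splits completely in $L$.

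In the prime ideal theorem for $L$ \cite[Theorem 5.33]{IK}, an exceptional zero can only lower the number of primes. So in the range $\exp(\sqrt{\log X})<\N v\leq X$, the primes split in $L$ satisfy $\sum1/\N v\leq\ell/(2[L:F])+O(1)$. For the critical primes this sum is $\ell/(2[F_d:F])+O(1)$. Hence the critical primes in this range with $\phi(\sigma_v)\neq0$ satisfy $\sum1/\N v\gg\ell$. Put $z_v=0$ on them in \eqref{HT}, and sum over $\phi$ and $\fa$. Since $\sum_\fa(pq)^{\nu(\fa)}/\N\fa\ll\ell^{O(1)}$, the total is negligible.

Finally, an integer is the norm of the conductor of at most $(\log X)^{O(1)}$ characters satisfying (G1). So at most $(\log X)^{O(1)}X/\N\fa$ of them have $\fa\mid\ff_\chi$. We use these bounds three times.
\begin{itemize}
\item The sum of $1/(\N v\,\N v')$ over pairs in a common interval below $X$ is $O(\Delta\ell)$.
\item If the grid of $\chi$ leaves $\CC(X)$, then $\N\ff_\chi>X(1+\Delta)^{-r}$. This allows $O(\Delta\ell X)$ values of the norm.
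\item For fixed $\Sigma$ there are $\Delta^{-1}(\log X)^{O(1)}$ sets $P_i$. Each one violating (G2) has $\sum_{v\in P_i}1/\N v\ll\exp(-\ell^3)$. Summing over $\Sigma$ costs a factor $O(\log X)$.
\end{itemize}
All three exceptional sets have negligible proportion.
\end{proof}

\subsection{A bilinear estimate}
The following estimate is of a standard kind. We include the proof because we need uniformity in the field.

\begin{lem}\label{bilinear}
Let $L$ be a number field of degree $D$ and absolute discriminant $d_L$. Let $\Xi$ be a set of primitive Hecke characters of finite order with $d_L\N\ff_\xi\leq Q$. Let $\Pi$ be a set of primes of $L$ of norm at most $Y$, where $Y\geq3$. Let $m$ be a positive integer with $Y^m\geq|\Xi|^2Q^4$. Then for $|\alpha_\xi|,|\beta_w|\leq1$,
\[\Bigl|\sum_{\xi\in\Xi}\sum_{w\in\Pi}\alpha_\xi\beta_w\xi(w)\Bigr|\leq|\Xi|^{1-1/(2m)}\,Y\,(2mD\log Y)^{O(D)},\]
with an absolute implied constant.
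\end{lem}
\begin{proof}
Put $Z=Y^m$. For $\xi\neq\xi'$, the convexity bound \cite{Ra} gives $|L(\frac12+it,\xi\bar\xi')|\leq Q^2(2+|t|)^{O(D)}$. This also holds with the Euler factors at $\ff_\xi\ff_{\xi'}$ removed. By Mellin inversion,
\[\Bigl|\sum_\fb\xi(\fb)\overline{\xi'(\fb)}e^{-\N\fb/Z}\Bigr|\leq Q^2Z^{1/2}(2D)^{O(D)}.\]
For $\xi=\xi'$ the sum is $\ll Z\zeta(1+1/\log Z)^D$. So for $|\alpha'_\xi|\leq1$,
\[\sum_{\N\fb\leq Z}\Bigl|\sum_\xi\alpha'_\xi\xi(\fb)\Bigr|^2\leq|\Xi|\,Z\,(2D\log Z)^{O(D)}.\]
By H\"older's inequality, the $m$-th power of the sum in the lemma is at most
\[|\Xi|^{m-1}\sum_\xi\Bigl|\sum_w\beta_w\xi(w)\Bigr|^m=|\Xi|^{m-1}\sum_{\N\fb\leq Z}\beta'_\fb\sum_\xi\alpha'_\xi\xi(\fb),\]
where $|\alpha'_\xi|=1$ and $\sum|\beta'_\fb|^2\leq m!\,(DY)^m$. Now apply Cauchy--Schwarz.
\end{proof}

\section{Markov model for the $\fp$-Selmer groups}\label{sec:first}
Fix a good grid $\CX$. Probabilities now refer to a uniform $\bv\in\CX$. Write $\be(x)=\exp(2\pi i\Tr_{k/\F_p}(x)/p)$ for $x\in k$, and $\mathbf1=(1,\dots,1)\in k^\CK$.

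Let $\CU(\bv)$ be the space of classes in $\RH^1(F,T)$ that satisfy the Selmer conditions for $\chi_\bv$ away from the $v_i$ with $i\in\CK$. Define
\[\ram:\CU(\bv)\to k^\CK,\qquad\phi\mapsto(\phi(\tau_{v_i}))_{i\in\CK}.\]
By Lemma \ref{local}, its kernel $\CU_0\subset\RH^1(G_{F,\Sigma},T)$ is independent of $\bv$. By Poitou--Tate duality its image is
\[U=\Bigl\{x\in k^\CK:\sum_it_ix_i\overline{\phi(\sigma_{v_i})}=0\text{ for all }\phi\in\CU_0\Bigr\}.\]
This is also independent of $\bv$, by the definition of types, and has codimension $O(|\Sigma|)$. Put
\[B_0(\phi,\phi')=\sum_{i\in\CK}t_i\,o_{v_i}(\phi)\overline{\phi'(\tau_{v_i})}.\]
By Lemma \ref{local} and the reciprocity law $\sum_vh_v(\phi,\phi')=0$, this form is hermitian. It depends on $\phi'$ only through $\ram(\phi')$, so it descends to $U$.

\begin{lem}\label{radical}
The map $\ram$ identifies $\Sel_\fp(A_{\chi_\bv})/\Sel^0(\chi_\bv)$ with the radical of $B_0$ on $U$ if $F\neq F_d$, and on $U/k\mathbf1$ if $F=F_d$.
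\end{lem}
\begin{proof}
Selmer classes map into the radical. If $\ram(\phi)$ is in the radical, the description of $U$ gives $\phi_0\in\CU_0$ with $o_{v_i}(\phi)=\phi_0(\sigma_{v_i})$ for all $i\in\CK$. Then $\phi-\phi_0$ is Selmer. By (G4), the Selmer classes killed by $\ram$ are those inflated from $F_d/F$. If $F=F_d$, the torsion class maps to $\mathbf1$.
\end{proof}

Define a group $\CH$ of hermitian $\CK\times\CK$ matrices according to three cases:
\begin{itemize}
\item[(A)] if $F\neq F_1$, the matrices with zero diagonal;
\item[(B)] if $F=F_1\neq F_d$, all symmetric matrices;
\item[(C)] if $F=F_d$, the symmetric matrices with $M\mathbf1=0$.
\end{itemize}
We view a matrix as the form $M(x,y)=\sum x_jM_{ji}\bar y_i$.

\begin{prop}\label{invariance}
Let $M\in\CH$ be uniform and independent of $\bv$. The laws of $B_0$ and $B_0+M|_U$ differ by $O(\exp(-\ell^3))$ in total variation.
\end{prop}
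\begin{proof}
The group of sesquilinear forms on $U$ has at most $q^{r^2}$ characters. So it suffices to show that $\E\,\Upsilon(B_0)\ll\exp(-c\ell^4)$ for each character $\Upsilon$ that is nontrivial on $\CH|_U$. Write $\Upsilon(M|_U)=\be(\sum Y_{ji}M_{ji})$ for arbitrary matrices $M$. Extend $Y$ by zero to all indices.

Suppose the primes of $P_j$ split completely in $F_1$, and let $v\in P_j\setminus\{v_j^0\}$. As $v$ and $v_j^0$ have the same type, Poitou--Tate duality gives a class $\phi_v\in\RH^1(F,T)$ that is trivial at $\Sigma$, is ramified only at $v$ and $v_j^0$, and takes the values $1$ and $-1$ at $\tau_v$ and $\tau_{v_j^0}$. Put $\phi_{v_j^0}=0$.

If $\phi\in\CU(\bv^0)$ lies over $x\in U$, then $\phi+\sum x_j\phi_{v_j}\in\CU(\bv)$ lies over $x$. Together with \eqref{product}, this shows that up to terms depending on a single coordinate of $\bv$,
\[B_0(x,y)=\sum_{i\in\CK}\sum_{j\neq i}t_i\bigl(x_j\phi_{v_j}(\sigma_{v_i})-x_iu_{v_j}(\sigma_{v_i})\bigr)\bar y_i,\]
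where $x_j=0$ for $j\notin\CK$.

Take indices $a<b$ whose primes split completely in $F_1$, and freeze the other coordinates. For $v\in P_a$, let $u_v^*\in\RH^1(F,\mu_p)$ be a class ramified outside $S$ only at $v$, with $u^*_v(\tau_v)=1$. It exists because the ring of $S$-integers is principal. Reciprocity and \eqref{cup} give
\begin{align*}
t_a\bigl(\phi_{v_b}(\sigma_{v_a})-\phi_{v_b}(\sigma_{v_a^0})\bigr)&=t_b\,\overline{\phi_{v_a}(\sigma_{v_b})-\phi_{v_a}(\sigma_{v_b^0})},\\
t_a\,u_{v_b}(\sigma_{v_a})&=t_b\bigl(u^*_{v_a}(\sigma_{v_b})-u^*_{v_a}(\sigma_{v_b^0})\bigr).
\end{align*}
So, up to unimodular factors depending on only one of $v_a$ and $v_b$, the value $\Upsilon(B_0)$ is $\xi_{v_a}(\sigma_{v_b})$. Here $\xi_v$ is the character of $G_{F_1}$ given by
\[\xi_v=\be\bigl(t_b((Y_{ab}+\overline{Y_{ba}})\phi_v-Y_{bb}u_v-Y_{aa}u_v^*)\bigr).\]
It is unramified outside $S\cup\{v,v_a^0\}$.

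We claim that $a,b$ can be chosen so that $\xi_v$ ramifies above $v$ whenever $v\neq v_a^0$. Evaluating at $\sigma\tau_v\sigma^{-1}$, we need the function
\begin{equation}\label{inertia}
\sigma\mapsto\Tr_{k/\F_p}\bigl((Y_{ab}+\overline{Y_{ba}})\psi(\sigma)-Y_{bb}-Y_{aa}\psi\bar\psi(\sigma)\bigr)
\end{equation}
to be nonzero on $G_F$.

In case (A), choose $a<b$ with $Y_{ab}+\overline{Y_{ba}}\neq0$. The Galois conjugates of $\psi$ modulo $\fp$ are distinct by (\textbf{H2}). They differ from $1$ and from $\psi\bar\psi$, because $\psi\not\equiv1$. The claim follows from the linear independence of characters.

In cases (B) and (C), the function \eqref{inertia} is the constant $Y_{ab}+Y_{ba}-Y_{aa}-Y_{bb}$. If this vanished for all $a<b$, then $\Upsilon$ would kill the $\CK\times\CK$ blocks of all the matrices $(e_a-e_b)(e_a-e_b)^{t}$, where $e_a$ denotes a unit vector. These blocks span $\CH$, using (G3) in case (B). This contradiction proves the claim.

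The characters $\xi_v$ with $v\neq v_a^0$ are therefore distinct, with conductors of norm $X_a^{O(1)}$. Apply Lemma \ref{bilinear} with $L=F_1$, $Y=X_b$ and $m=O(1)$. By (G2), the average over $v_a,v_b$ is
\[\ll|P_a|^{-1/(2m)}\exp(\ell^3)(\log X)^{O(1)}\ll\exp(-c\ell^4).\qedhere\]
\end{proof}

\begin{lem}\label{matrix}
Let $M_N$ be a random $N\times N$ hermitian matrix over $k$, with independent uniform entries above the diagonal. Suppose that its diagonal is either fixed, or independent and uniform. Exclude the fixed case if $p=2$ and $\epsilon=1$. Then each nonzero vector lies in the kernel with probability at most $q^{1-N}$. The law of the corank is within $O(e^{-cN})$ of $\sD$ in total variation.
\end{lem}
\begin{proof}
If $x_j\neq0$, the entries of $xM_N$ other than the $j$-th are independent and uniform. This proves the first assertion, and shows that $\E\,q^{\mathrm{corank}}\leq1+q$.

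Suppose $M_n$ has corank $s$, and add a row and a column. With probability $1-q^{-s}$ the new column is outside the image of $M_n$, and the corank drops by one. Otherwise the column is $M_nz$ with $z$ uniform. The corank then rises by one if the new diagonal entry equals $\bar z^tM_nz$, and stays the same if not. Equality has probability $q^{-\epsilon}$ for a uniform diagonal. For a fixed diagonal it has probability $q^{-\epsilon}+O(q^{-(n-s)/2})$, by the evaluation of Gauss sums.

So, up to $O(q^{-n/2})$, the corank moves by the Markov chain of \cite[\S5]{Shu}:
\[m_{s,s-1}=1-q^{-s},\qquad m_{s,s}=(1-q^{-\epsilon})q^{-s},\qquad m_{s,s+1}=q^{-s-\epsilon}.\]
This chain is irreducible and aperiodic, and $\sD$ satisfies detailed balance for it. The drift inequality $\sum_{s'}m_{s,s'}q^{s'}\leq q^{s-1}+q$ holds. So after $j$ steps from $s$, its law is within $O(q^se^{-cj})$ of $\sD$ \cite[Theorem 15.0.1]{MT}. Apply this from $n=\lfloor N/2\rfloor$ to $n=N$.
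\end{proof}

Fix an integer $g\geq2$. Call $x\in k^\CK$ \emph{balanced} if
\[\Bigl|\sum_{i\in\CW_j}\be(x_i)\Bigr|\leq\tfrac12q^{-g}|\CW_j|\qquad(j=1,2).\]
Call $\bv$ balanced if $\ram(\phi)$ is balanced for every $\phi\in\Sel_\fp(A_{\chi_\bv})$ outside $\Sel^0(\chi_\bv)$.

\begin{thm}\label{firstgrid}
Let $\theta$ be small enough in terms of $g$, and let $r_1=\dim_k\Sel_\fp(A_{\chi_\bv})/\Sel^0(\chi_\bv)$. On a good grid, the law of $r_1$ is at negligible distance from $\sD$, and $\E\,q^{r_1}\ll1$. The proportion of unbalanced $\bv$ is negligible.
\end{thm}
\begin{proof}
By Lemma \ref{radical} and Proposition \ref{invariance}, we may replace $B_0$ by $B_0+M|_U$ and condition on $B_0$. In case (B) this is a uniform symmetric form on $U$. In case (C) it is a uniform symmetric form on $U/k\mathbf1$.

In case (A), take a basis of $U$ in reduced echelon form. Condition also on the entries of $M$ that involve a non-pivot index. The Gram matrix then has fixed diagonal and independent uniform entries above it.

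So Lemma \ref{matrix} applies in all cases, with $N\geq\dim U-1\gg\ell$. This gives the first two assertions. By Hoeffding's inequality and (G3), there are $O(q^{|\CK|}e^{-c\ell})$ unbalanced vectors, where $c>0$ depends on $g$ but not on $\theta$. Each relevant one lies in the radical with probability at most $q^{2-\dim U}\leq q^{-|\CK|+O(\theta\ell)}$. For small $\theta$ the union bound is negligible.
\end{proof}

Together with Proposition \ref{grids}, this proves Theorem \ref{first}.

\section{Passage to higher Selmer groups}\label{sec:higher}
Assume $d=1$. Fix $g$, $\theta$ and a good grid $\CX$ as in Theorem \ref{firstgrid}.

\subsection{Cocycles on a free group}
Let $\CG$ be the Galois group over $F$ of the maximal pro-$p$ extension of $F_1$ unramified outside $\Sigma\cup\bigcup_iP_i$. Choose topological generators for one decomposition group $G_w$ at each $w\in\Sigma$. Call them $\gamma_1,\dots,\gamma_{r'}$, where $r'=O(\ell)$.

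These elements and the $\tau_v$, for $v\in\bigcup_iP_i$, generate $\CG$. Indeed, the closed subgroup they generate surjects onto $\Gal(F_1/F)$, since the ring of $S$-integers of $F$ is principal. So, modulo the Frattini subgroup of the pro-$p$ part of $\CG$, it contains all inertia groups over $F_1$ and all decomposition groups over $F_1$ above $S$. These generate the pro-$p$ part, since the ring of $S$-integers of $F_1$ is principal.

Let $\CF$ be the free profinite group on these generators, and put $\CN=\ker(\CF\to\CG)$. For $\bv\in\CX$ and $x=(x_i;x'_j)\in W^{r+r'}$, let $\phi_{\bv,x}:\CF\to W_{\chi_\bv}$ be the unique cocycle with
\[\phi_{\bv,x}(\tau_{v_i})=x_i,\qquad\phi_{\bv,x}(\gamma_j)=x'_j,\qquad\phi_{\bv,x}(\tau_v)=0\text{ for all other }v.\]
Put
\[Z_n(\bv)=\{x\in W[\lambda^n]^{r+r'}:\phi_{\bv,x}(\CN)=0\}.\]
This module parametrizes the cocycles $G_{F,\Sigma'}\to W_{\chi_\bv}[\lambda^n]$, where $\Sigma'=\Sigma\cup\{v_1,\dots,v_r\}$.

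Say that a function from $\CX$ to an abelian group has \emph{degree at most $n$} if it is a sum of functions each depending on at most $n$ coordinates.

\begin{lem}\label{degree}
Fix $\gamma\in\CF$. If $z\in W[\lambda^n]$, then $\bv\mapsto\psi\chi_\bv(\gamma)z$ has degree at most $n-1$. If $x\in W[\lambda^n]^{r+r'}$, then $\bv\mapsto\phi_{\bv,x}(\gamma)$ has degree at most $n$.
\end{lem}
\begin{proof}
In \eqref{product}, write each factor as $1+(\omega^{u_{v_i}}-1)$ and expand. A product of $n$ of the terms $\omega^{u_{v_i}}-1$ kills $z$. This proves the first assertion.

For the second, we may assume by continuity that $\gamma$ is a word in the generators. The cocycle relation writes $\phi_{\bv,x}(\gamma)$ as a sum of terms $\pm\psi\chi_\bv(\gamma')\phi_{\bv,x}(\gamma'')$. Here $\gamma'$ is an initial segment of $\gamma$ and $\gamma''$ is a generator. The value $\phi_{\bv,x}(\gamma'')$ depends on at most one coordinate of $\bv$.
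\end{proof}

Let $J$ be a set of indices. A \emph{$J$-box} consists of $\bv\in\CX$ and a second choice $v'_j\in P_j$ for each $j\in J$. Its vertices $\bv^z$, for $z\in\{0,1\}^J$, use $v'_j$ exactly when $z_j=1$. Write $\square_J$ for the iterated difference over a box: in each direction, take the value at $v'_j$ minus the value at $v_j$. It kills functions of degree less than $|J|$.

For $H:\CX\to\mathbb C$, let $\|H\|_J^{2^{|J|}}$ be the average over $J$-boxes of $\prod_zH(\bv^z)$, with the factors conjugated when $\sum z_j$ is odd. Suppose $|H_j|\leq1$ and $H_j$ is independent of the $j$-th coordinate. Applying Cauchy--Schwarz once in each direction gives the usual box norm inequality
\begin{equation}\label{box}
\Bigl|\E\,H\prod_{j\in J}H_j\Bigr|\leq\|H\|_J.
\end{equation}

Fix $1\leq n\leq\ell$. For a submodule $Z\subset W[\lambda^{n+1}]^{r+r'}$, put
\[E_Z=\{\bv\in\CX:Z_{n+1}(\bv)=Z\}.\]
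There are $\exp(O(\ell^3))$ such submodules, since each is generated by $r+r'$ elements.

\begin{lem}\label{remove}
If $|J|=n+2$, then $|\E\,1_{E_Z}H|\leq\exp(O(\ell^5))\,\|H\|_J$ for every $H$.
\end{lem}
\begin{proof}
By Lemma \ref{degree}, the set $\{\bv:Z'\subset Z_{n+1}(\bv)\}$ is the zero set of a function of degree at most $n+1$ with values in a finite abelian group. Its indicator is the average of the characters of that group, composed with this function. Each such composite has the form $\prod_{j\in J}H_j$. So \eqref{box} bounds the average of $H$ against this indicator by $\|H\|_J$.

Now apply M\"obius inversion in the lattice of submodules $Z'\supset Z$. Chains have length $O(\ell^2)$, so the absolute values of the coefficients sum to $\exp(O(\ell^5))$.
\end{proof}

\subsection{Equidistribution of the pairings}
Let $\bv\in E_Z$. By Lemma \ref{CT}(1), the Selmer cocycles killed by $\lambda^n$ are the $\phi_{\bv,x}$ with $x\in\lambda Z$ that satisfy the local conditions at $S$. The restriction of $\phi_{\bv,x}$ to $G_w$, for $w\in\Sigma$, depends only on $x$. The coordinates of a coboundary are also independent of $\bv$.

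So $\CS[\lambda^n]$ and the spaces $V_1,\dots,V_n$ are the same for all $\bv\in E_Z$, and so is the property of being balanced. The form $B_n$ still varies.

\begin{prop}\label{equi}
There is $c_1>0$, depending on $g$, with the following property. Let $1\leq n\leq c_1\ell$, and suppose that $E_Z$ consists of balanced points. Let $y_1,\dots,y_{g'}\in V_n$ be linearly independent, with $g'\leq g$. Let $Y$ be a $g'\times g'$ matrix over $k$ with $Y+(-1)^n\overline Y^t\neq0$. Then
\[\E\;1_{E_Z}\,\be\Bigl(\sum_{\mu,\nu}Y_{\mu\nu}B_n(y_\mu,y_\nu)\Bigr)\ll\exp\bigl(-(\log X)^{1/10}\bigr).\]
\end{prop}
\begin{proof}
We take $c_1$ so small that $p^n\leq(\log X)^{1/10}$ and $n+1\leq\frac12q^{-g}c_0\ell$.

\smallskip\noindent\emph{Step 1: extension to the grid.}
Choose $x^\mu\in Z$ such that, on $E_Z$, the cocycle $\lambda\phi_{\bv,x^\mu}$ is Selmer and $\lambda^n\phi_{\bv,x^\mu}$ represents $y_\mu$. Put $y_{\mu i}=\lambda^nx^\mu_i\in T=k$. Let $Y'_{\mu i}\in R$ lift $t_i\sum_\nu Y_{\mu\nu}\overline{y_{\nu i}}$, with zero lifted to zero.

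Choose a lift $\tilde\sigma_v\in\CF$ of each $\sigma_v$. Define $f:\CX\to W$ by
\begin{equation}\label{f}
f(\bv)=\sum_{i\in\CK}\sum_\mu Y'_{\mu i}\Bigl(\phi_{\bv,x^\mu}(\tilde\sigma_{v_i})-\frac{\psi\chi_\bv(\sigma_{v_i})-1}{\lambda}\,x_i^\mu\Bigr).
\end{equation}
On $E_Z$, the function $f$ does not depend on the lifts. By Lemma \ref{CT}(2), it differs there from $\sum Y_{\mu\nu}B_n(y_\mu,y_\nu)$ by a constant, namely the sum of the terms at $\Sigma$. Extend $\be$ from $T$ to a character of $W$. We must bound $\E\,1_{E_Z}\be(f)$.

\smallskip\noindent\emph{Step 2: choice of directions.}
Choose $\alpha,\beta$, possibly equal, such that
\[\kappa=Y_{\alpha\beta}+(-1)^n\overline{Y_{\beta\alpha}}\neq0.\]
Exchanging them if necessary, assume $Y_{\alpha\beta}\neq0$.

Every nontrivial linear combination of the vectors $(y_{\mu i})_{i\in\CK}$ is balanced. By Fourier inversion, the pattern $(y_{\mu i})_\mu$ takes each value in $k^{g'}$ for at least $\frac12q^{-g}|\CW_j|$ indices $i\in\CW_j$. So we can choose:
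\begin{itemize}
\item a set $I\subset\CW_1$ of $n$ indices with pattern zero;
\item an index $a\in\CW_1$ whose pattern is the $\alpha$-th unit vector;
\item an index $b\in\CW_2$ whose pattern is the $\beta$-th unit vector.
\end{itemize}
Put $J=I\cup\{a,b\}$. Partition $\CX$ into at most $p^{2n}$ classes according to the values $u_{v_i}(\sigma_{v_a})$ and $u_{v_i}(\sigma_{v_b})$ for $i\in I$.

By Lemma \ref{remove}, it suffices to prove for each class $\mathcal Y$ that
\begin{equation}\label{goal}
\E_{\mathrm{lifts}}\|1_{\mathcal Y}\be(f)\|_J^{2^{n+2}}\ll\exp\bigl(-\tfrac13(\log X)^{1/4}\bigr).
\end{equation}
Here the $\tilde\sigma_v$ are independent and Haar distributed in their cosets of $\CN$. Indeed, $\E\,1_{E_Z}1_{\mathcal Y}\be(f)$ does not depend on the lifts, and $2^n\leq(\log X)^{1/10}$.

The left side of \eqref{goal} is the average of $\be(\square_Jf)$ over lifts and $J$-boxes, where boxes not contained in $\mathcal Y$ count as zero. By (G2), we may discard the boxes with $v_j=v'_j$ for some $j\in J$.

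\smallskip\noindent\emph{Step 3: the difference over a box.}
Fix a remaining box in $\mathcal Y$. In \eqref{f}, the terms with $i\in I$ are zero. For $i\notin J$ the element $\tilde\sigma_{v_i}$ is fixed on the box, so $\square_J$ kills the term by Lemma \ref{degree}. For $i=a,b$, the value $\chi_\bv(\sigma_{v_i})$ does not change in the directions $I$, because the box lies in $\mathcal Y$. So only the values of the cocycles at $\tilde\sigma_{v_a}$ and $\tilde\sigma_{v_b}$ contribute.

Put $\Lambda=k[\zeta_i:i\in I]/(\zeta_i^2)$, and let $\tp:\Lambda\to k$ be the coefficient of $\prod_i\zeta_i$. Let $\CG$ act on $\Lambda$ by the character
\[\Psi=\psi\prod_{i\in I}\bigl(1+(u_{v'_i}-u_{v_i})\zeta_i\bigr).\]
Let $\Phi:\CF\to\Lambda$ be the cocycle with values $1$ at $\tau_{v'_a}$, $-1$ at $\tau_{v_a}$, and $0$ at the other generators. Define $\Phi'$ in the same way with $b$ in place of $a$. We claim that
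\begin{equation}\label{difference}
\square_Jf=t_bY_{\alpha\beta}\tp\bigl(\Phi(\tilde\sigma_{v'_b})-\Phi(\tilde\sigma_{v_b})\bigr)+t_aY_{\beta\alpha}\tp\bigl(\Phi'(\tilde\sigma_{v'_a})-\Phi'(\tilde\sigma_{v_a})\bigr).
\end{equation}

To see this, let $\mathcal A$ be the $R$-algebra of functions $\{0,1\}^I\to R$ generated by $\zeta_i=\lambda z_i$. As $\zeta_i^2=\lambda\zeta_i$, the squarefree monomials form a basis and $\mathcal A/\lambda\mathcal A=\Lambda$. On $\mathcal A$, the operator $\square_I$ is $\lambda^n$ times the coefficient of $\prod_i\zeta_i$.

Fix the coordinates $a$ and $b$ at either of their values. The characters $\psi\chi_{\bv^z}$, for $z\in\{0,1\}^I$, form one character with values in $\mathcal A^\times$. Its reduction is $\Psi$, whichever values were fixed.

Write $x^\mu=\lambda^{-n-1}\hat x$ with $\hat x\in R^{r+r'}$, and consider the $R$-valued cocycles defined by $\hat x$ at the vertices. For $i\in I$, their values at $\tau_{v_i}$ and $\tau_{v'_i}$ are the functions $\hat x_i(1-z_i)$ and $\hat x_iz_i$. These lie in $\mathcal A$, because $\hat x_i\equiv y_{\mu i}=0\pmod\lambda$. At the other generators the values are constant. So these cocycles form one $\mathcal A$-valued cocycle, and $\square_I\phi_{\bv,x^\mu}$ is $\tp$ of its reduction modulo $\lambda$.

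Replacing $v_a$ by $v'_a$ adds $y_{\mu a}\Phi$ to this reduction. Replacing $v_b$ by $v'_b$ adds $y_{\mu b}\Phi'$. By the choice of the patterns at $a$ and $b$, this gives \eqref{difference}.

\smallskip\noindent\emph{Step 4: averaging over the lifts.}
We have $\Psi(\tau_{v'_i})=1+\zeta_i$ and $\Psi^q=\psi$. So by (\textbf{H2}), the values of $\Psi$ span $\Lambda$ over $\F_p$.

On $\CN$ the cocycle $\Phi$ is a homomorphism. Its image is stable under $\Psi$, so it is an ideal of $\Lambda$. Every nonzero ideal contains $k\prod_i\zeta_i$. Hence the average of $\be(\square_Jf)$ over the lifts is zero unless
\begin{equation}\label{descend}
\Phi(\CN)=0,\qquad\text{and also }\Phi'(\CN)=0\text{ if }Y_{\beta\alpha}\neq0.
\end{equation}

\smallskip\noindent\emph{Step 5: reciprocity.}
Suppose that $\Phi$ and $\Phi'$ both kill $\CN$, so that they are cocycles on $G_F$. Extend conjugation to $\Lambda$ by $\bar\zeta_i=-\zeta_i$. Then $\Psi\overline\Psi=\psi\bar\psi$, so $x\bar y$ is an equivariant pairing into $\Lambda(1)$. The local invariants of $\Phi\cup\Phi'$ sum to zero.

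At $\Sigma$ both cocycles vanish. At any other prime, apart from $v_a,v'_a,v_b,v'_b$, both vanish on inertia. There the cup product is inflated from $\widehat\Z$, and so is zero. At the four remaining primes $\Psi$ is locally trivial, since they are critical and the box lies in $\mathcal Y$. So \eqref{cup} gives
\[t_b\bigl(\Phi(\sigma_{v'_b})-\Phi(\sigma_{v_b})\bigr)=t_a\,\overline{\Phi'(\sigma_{v'_a})-\Phi'(\sigma_{v_a})}.\]
Now $\tp(\bar x)=(-1)^n\overline{\tp(x)}$ and $\be(\bar x)=\be(x)$. So whenever \eqref{descend} holds, \eqref{difference} gives
\begin{equation}\label{symbol}
\be(\square_Jf)=\be\bigl(t_b\kappa\tp(\Phi(\sigma_{v'_b})-\Phi(\sigma_{v_b}))\bigr).
\end{equation}
If $Y_{\beta\alpha}=0$, this is immediate without reciprocity.

\smallskip\noindent\emph{Step 6: cancellation.}
Fix all the primes of the box except $v'_a$ and $v'_b$. The conditions that the box is nondegenerate, lies in $\mathcal Y$ and satisfies \eqref{descend} split into a condition on $v'_a$ and a condition on $v'_b$.

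Let $L$ be the fixed field of $\ker\Psi$. Its degree is $D\ll(\log X)^{1/10}$. For each admissible $v'_a$, the function
\[\xi_{v'_a}=\be(t_b\kappa\tp\Phi)\]
is a character of $G_L$, ramified only above $v_a$ and $v'_a$. It does ramify above $v'_a$, because the elements $\Phi(\sigma\tau_{v'_a}\sigma^{-1})=\Psi(\sigma)$ span $\Lambda$. So these characters are distinct.

Each admissible $v'_b$ splits completely in $L$, and $\sigma_{v'_b}$ is the Frobenius of a prime of $L$ of the same norm. Up to a factor depending only on $v'_a$, the right side of \eqref{symbol} is the value of $\xi_{v'_a}$ at that prime.

The extension $L/F_1$ is tamely ramified, and only above the $v_i,v'_i$ with $i\in I$. Since $I\cup\{a\}\subset\CW_1$, we can take $\log Q\ll Dn(\log X)^{1/2}$ in Lemma \ref{bilinear}. As $\log X_b\geq(\log X)^{3/4}$, the lemma applies with $m=1$ and $Y=X_b$. By (G2), the average over $v'_a,v'_b$ is at most
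\[|P_a|^{-1/2}\exp(\ell^3+O(D\ell))\ll\exp\bigl(-\tfrac13(\log X)^{1/4}\bigr).\]
This proves \eqref{goal}.
\end{proof}

\section{The distribution of the $\fp^\infty$-Selmer groups}
We keep the assumption $d=1$, so $p$ is odd or $\epsilon=1/2$. Every $(-1)^n$-hermitian matrix over $k$ is then of the form $M+(-1)^n\overline M^t$. So every nontrivial character of the group of such forms is given by a matrix $Y$ as in Proposition \ref{equi}. On $k^r$ this group has order
\[H_n(r)=q^{r^2/2+(-1)^n(\epsilon-1/2)r}.\]
Let $H_n^\times(r)$ be the number of its nondegenerate elements. By Proposition \ref{grids}, it suffices to prove Theorem \ref{main} uniformly on good grids.

\begin{proof}[Proof of Theorem \ref{main}(1)]
Put $r_n=\dim_k\lambda^{n-1}(\Gamma[\lambda^n])$ and $m_n=r_n-r_{n+1}$. Take $g\geq\max(2,r_1)$.

Apply Proposition \ref{equi} to a basis of $V_n$, use Fourier inversion, and sum over the $\exp(O(\ell^3))$ modules $Z$. We find that on the balanced points with $\dim V_j=r_j$ for $j\leq n$, the form $B_n$ is uniformly distributed, up to a negligible absolute error. Its radical is $V_{n+1}$. By Theorem \ref{firstgrid} and induction, the probability that $\CS\cong\Gamma$ is, up to a negligible error,
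\begin{equation}\label{chain}
\sD(r_1)\prod_{n\geq1}\binom{r_n}{m_n}_{\!q}\frac{H_n^\times(m_n)}{H_n(r_n)}=\sD(0)\,q^{(1-\epsilon)r_1}\prod_{n\geq1}\frac{H_n^\times(m_n)}{H_n(r_n)\prod_{i=1}^{m_n}(q^i-1)}.
\end{equation}

Write $\Gamma=\bigoplus(R/\lambda^n)^{m_n}$. Counting Gram matrices shows that $\Gamma$ has $\prod_nH_n(r_n)$ hermitian pairings. A pairing is perfect exactly when, for each $n$, the diagonal block of size $m_n$ is nondegenerate after multiplying by $\lambda^n$ and reducing modulo $\lambda$. These reductions are independent uniform $(-1)^n$-hermitian matrices. Hence
\[|\Herm^\times(\Gamma)|=\prod_n\frac{H_n(r_n)H_n^\times(m_n)}{H_n(m_n)},\qquad|\Aut_R(\Gamma)|=\prod_nq^{r_n^2}\prod_{i=1}^{m_n}(1-q^{-i}).\]
The quotient of $\sD(0)|\Herm^\times(\Gamma)|/|\Aut_R(\Gamma)|$ by \eqref{chain} is therefore a power of $q$, with exponent
\[\sum_{n\geq1}\Bigl(\frac{m_n}2+(-1)^n\bigl(\epsilon-\tfrac12\bigr)(r_n+r_{n+1})\Bigr)-(1-\epsilon)r_1=0.\qedhere\]
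\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Take $g=2$, and let $\mathsf a_n=\E\,1_{\mathrm{balanced}}(|V_n|-1)$. Theorem \ref{firstgrid} gives $\mathsf a_1\ll1$. By orthogonality,
\[|V_{n+1}|-1=\frac1{|V_n|}\sum_{0\neq x\in V_n}\ \sum_{y\in V_n}\be(B_n(x,y)).\]
Let $n\leq c_1\ell$, and sum this over a balanced set $E_Z$. Proposition \ref{equi} applies to each term with $y\notin kx$. It also applies when $y=sx$ and $\bar s+(-1)^ns\neq0$.

Let $q_n$ be the number of $s\in k$ with $\bar s+(-1)^ns=0$. Then $q_nq_{n+1}=q$. Also $|V_n|\geq q$ whenever $V_n\neq0$, and $|V_n|\leq q^{O(\ell)}$. Summing over $Z$ gives
\[\mathsf a_{n+1}\leq\frac{q_n}{q}\,\mathsf a_n+O\bigl(\exp(-(\log X)^{1/11})\bigr).\]
So $\mathsf a_n\ll q^{-n/2}$ for $n\leq c_1\ell$. If $\CS$ is infinite, then $V_n\neq0$ for all $n$. Take $n=\lfloor c_1\ell\rfloor$, and recall that the unbalanced points have negligible proportion.
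\end{proof}

\section{Supplementary proofs}
\begin{proof}[Proof of Theorem \ref{Fermat}]
(1) The curves $E_\delta:x^3+y^3=\delta$ are the cubic twists of $E_1$, and Theorem \ref{main} applies with $\CO=\Z[\omega]$. So $E_\delta(F)$ is finite for all but a negligible proportion of $\delta$. For such $\delta$, a solution $(x,y)$ gives a torsion point $(x\delta^{-1/3},y\delta^{-1/3})$ of $E_1$ with field of definition $F(\sqrt[3]\delta)$. As in \cite{DT}, Northcott's theorem leaves only finitely many $\delta$.

(2) Let $S$ contain the places above $p$ and $\infty$, with $\CO_S$ principal. For $\alpha\in F^\times$, let $\fa(\alpha)$ be the product of the primes $v\notin S$ with $p\nmid v(\alpha)$. Its norm is comparable to that of the conductor of $F(\sqrt[p]\alpha)/F$. Each ideal $\fa$ comes from $O(p^{\nu(\fa)})$ classes $\alpha$.

A solution for $\delta$ gives coprime $x,y\in\CO_S$ with $x^p+y^p\in\delta F^{\times p}$. The $p$ factors $L_i=x+\omega^iy$ are nonzero and pairwise coprime in $\CO_S$. Hence $\prod_i\fa(L_i)=\fa(\delta)$. Choose distinct $i,j,l$ for which the three norms $\N\fa(L_i)$, $\N\fa(L_j)$, $\N\fa(L_l)$ are the smallest. Put
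\[u=\frac{L_i}{L_l},\qquad\alpha=\frac{L_iL_j}{L_l^2},\qquad\mu=\frac{\omega^j-\omega^l}{\omega^i-\omega^l}.\]
Then $\N\fa(\alpha)\leq\N\fa(\delta)^{3/p}$ and $\alpha=u(\mu u+1-\mu)$. Both $\mu$ and $1-\mu$ are $S$-units. So $u$ is the first coordinate of an $F$-point on the curve
\[C_\alpha:\ \alpha w^p=u(\mu u+1-\mu),\]
which depends only on $i,j,l$ and the class of $\alpha$. Moreover $u$ and $i,l$ determine $(x:y)$, and hence the class of $\delta$.

The curve $C_\alpha$ has genus $(p-1)/2\geq2$. Its Jacobian has good reduction outside $S$ and $\fa(\alpha)$. It carries an action of $\Z[\omega]$, with $(1-\omega)$-torsion isomorphic to $\mu_p$. Descent by $1-\omega$ bounds its rank by $O(1+\nu(\fa(\alpha)))$.

By \cite[Theorem 1.1]{DGH}, a curve of genus at least two over $F$ has at most $C^{1+\rho}$ rational points. Here $\rho$ is the rank of its Jacobian, and $C$ depends only on the genus and $[F:\Q]$. Thus $|C_\alpha(F)|\leq C_1^{1+\nu(\fa(\alpha))}$ for a constant $C_1$, and
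\[\Sol_p(X)\ll\sum_{\N\fa\ll X^{3/p}}(pC_1)^{\nu(\fa)}\ll X^{3/p}(\log X)^{O(1)}.\]

For the lower bound, Schanuel's theorem gives $\gg X^{2/p}$ points $(x:y)\in\PP^1(F)$ of relative height at most $cX^{1/p}$. If $c$ is small, each one with $x^p+y^p\neq0$ gives a solvable class $\delta$ counted by $\Sol_p(X)$. Since $\fa(\alpha)\mid\fa(\delta)$, the bound on $|C_\alpha(F)|$ shows that a given $\delta$ arises from at most $\exp(O(1+\nu(\fa(\delta))))\ll X^\varepsilon$ points.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Enlarge $F$ so that $\psi\equiv1\pmod{\lambda^2}$, and write $\chi=\omega^u$. Let $\CS_0(\chi)$ be the group of homomorphisms $G_F\to\F_p$ that are locally trivial at $S$, unramified wherever $\chi$ is, and locally multiples of $u$ at the remaining primes. For a given $S$, this group does not depend on $A$.

At a ramified prime $v\notin S$ we have $(\psi\chi-1)/\lambda\equiv u\pmod\lambda$. So the local condition in $\RH^1(F_v,W[\lambda])$ is $u\otimes W[\lambda]$. It follows that $\CS_0(\chi)\otimes W[\lambda]$ is the part of the $\lambda$-Selmer group that is trivial at $S$. Hence the map
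\[\CS_0(\chi)\otimes W[\lambda]\to\Sel_{\fp^\infty}(A_\chi)[\lambda]\]
has kernel and cokernel of bounded order. In the same way, $\dim_k\Sel_\fp(A_\chi)=\dim\CS_0(\chi)+O(1)$.

Suppose $d\geq2$. The source of the displayed map is free over $R/\fp^d$. So $\Sel_{\fp^\infty}(A_\chi)\cong k^{2m}$ is possible only for bounded $m$. But $k^{2m}$ has a perfect hermitian pairing for every $m$, so the formula of Theorem \ref{main}(1) fails. The curve $y^2=x^3-x$ over $\Q(\zeta_8)$, with $p=2$, is an example in which (\textbf{H2}) holds.

Suppose instead that $k\neq\F_p$. Take a second variety $A'$ with residue field $\F_p$: a Fermat Jacobian if $p$ is odd, or the curve just mentioned if $p=2$. Take $F$ and $S$ large enough for both $A$ and $A'$. Their Selmer ranks then differ by $O(1)$. Theorem \ref{first} for $A'$ shows that the upper and lower densities of the event $\dim_k\Sel_\fp(A_\chi)\geq r$ are $p^{-r^2/2+O(r)}$. The tail of $\sD$ is $q^{-r^2/2+O(r)}$, so the conclusion of Theorem \ref{first} fails for $A$.
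\end{proof}

\end{document}
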